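# Degenerate Virasoro modules, modular invariance and the classification of compact conformal field theories of central charge 1

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1988 Ginsparg listed the known compact unitary conformal field theories of central charge 1: the circle theories, their reflection orbifolds and three isolated theories. Kiritsis showed that the partition function of every rational theory is on this list. We prove that the list is complete without assuming rationality. Every compact, unitary, modular invariant full vertex operator algebra of central charge $(1,1)$ has one of Ginsparg's partition functions, and is determined by it up to isomorphism.

## 0 Introduction

The study of two-dimensional conformal field theories through representations of the Virasoro algebra began with Belavin, Polyakov and Zamolodchikov [BPZ]. A unitary theory of central charge $c<1$ is built from finitely many Virasoro modules, and this finiteness underlies the ADE classification [CIZ]. At $c=1$ it is lost. There is a unitary module of every lowest weight $h\ge0$, and theories occur in continuous families.

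The known compact unitary theories with $c=1$ were listed by Ginsparg [G] (see also [DVV]). They are the free boson on a circle, its orbifold by the reflection, and the orbifolds of the self-dual circle by the tetrahedral, octahedral and icosahedral groups. It has been conjectured since then that there are no others.

Kiritsis [Ki] proved the conjecture for the partition functions of *rational* theories. His argument uses the Serre–Stark theorem, so it needs the partition function to be built from finitely many modular forms. This fails for all but countably many theories on the list. Later work has mainly concerned chiral algebras. Carpi [C] and F. Xu [X] classified conformal nets with $c=1$ under conditions on their Virasoro spectrum. S. Xu [X2] has recently classified the strongly rational vertex operator algebras whose central and effective central charges are 1. The structure of full theories possessing currents was described by Moriwaki [Mo]. We know of no earlier proof of the conjecture for irrational theories, even for partition functions.

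In this paper we prove the conjecture, both for partition functions and for operator product expansions. The strategy comes from Huang [H1], who studied a vertex operator algebra through a tensor product of Virasoro algebras inside it. Singular vectors give the differential equations of [BPZ], these give a tensor category, and intertwining operators for the large algebra are controlled by restriction to the subalgebra.

We apply this strategy to the left and right Virasoro algebras of an unknown theory. The tensor category of degenerate modules identifies a larger subalgebra, and restriction to that subalgebra determines the operator product expansion. But we must first show that degenerate modules occur at all, and this is the main new step.

We regard the spectrum as a measure on the plane that equals its own Fourier transform. Singular vectors make the measure signed, but its negative part lies on two families of parallel lines. We multiply by a function vanishing on these lines and apply Cohen's idempotent theorem [Co], in a way that goes back to Meyer [Me]. Modular invariance then recovers what the multiplication destroyed.

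Our results concern completeness and uniqueness. We do not repeat the construction of the models on the list, and we do not treat theories with continuous spectrum. The uniqueness of the icosahedral theory uses the strong rationality of its chiral algebra, recently proved in [X1] (see also [R]).

Sections 1 and 2 review full vertex operator algebras and the representation theory at $c=1$. The results are stated in Section 3. Theorems 3.2, 3.3, 3.5, 3.6 and 3.7 are proved in Sections 4, 5, 6, 7 and 8, respectively.

## 1 Full vertex operator algebras

We use the formulation of [Mo] and [AMT], a variant of that of Huang and Kong [HK].

A *full vertex operator algebra* is a space $F=\bigoplus_{h,\bar h\in\mathbb R}F_{h,\bar h}$, with $F_{h,\bar h}=0$ unless $h-\bar h\in\mathbb Z$. It has a vacuum $\mathbf 1$, commuting Virasoro elements $\omega,\bar\omega$ that define the grading, and vertex operators
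$$Y(a,z)=\sum_{r-s\in\mathbb Z}a(r,s)z^{-r-1}\bar z^{-s-1}$$
with the usual truncation, vacuum, grading and derivative properties. The main axiom concerns the matrix coefficients of
$$Y(a_1,z_1)Y(a_2,z_2)a_3,\qquad Y(a_2,z_2)Y(a_1,z_1)a_3,\qquad Y(Y(a_1,z_1-z_2)a_2,z_2)a_3 .$$
They converge absolutely for $|z_1|>|z_2|$, $|z_2|>|z_1|$ and $|z_2|>|z_1-z_2|$, respectively, to restrictions of one real analytic function on $\{z_1z_2(z_1-z_2)\ne0\}$.

We call $F$ *unitary* if it has a positive definite Hermitian form and an antilinear involutive automorphism $\kappa$ such that the bilinear form $\langle\kappa a,b\rangle$ is invariant.

**Definition 1.1.** A *$c=1$ theory* is a unitary full vertex operator algebra with both central charges equal to 1, such that $F_{0,0}=\mathbb C\mathbf 1$ and
$$Z_F(\tau)=\sum_{h,\bar h}\dim F_{h,\bar h}\,q^{h-1/24}\bar q^{\bar h-1/24},\qquad q=e^{2\pi i\tau},$$
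converges on the upper half plane and satisfies $Z_F(-1/\tau)=Z_F(\tau)$.

We need the following standard facts about such a theory.

1. The spaces $V=\bigoplus_hF_{h,0}$ and $\bar V=\bigoplus_{\bar h}F_{0,\bar h}$ are commuting unitary vertex operator algebras. The operator $Y$ satisfies the Jacobi identity with respect to their elements, and $Y(a,z)b=e^{zL(-1)+\bar z\bar L(-1)}Y(b,-z)a$ [Mo].

2. Let $A\subset V$ and $\bar A\subset\bar V$ be $\kappa$-stable subalgebras containing $\omega$ and $\bar\omega$. By unitarity, $F$ is a direct sum of tensor products of irreducible $A$- and $\bar A$-modules. A component of $Y$ among three summands is an intertwining operator for $A$ in $z$ and for $\bar A$ in $\bar z$. When the fusion rules are at most 1, it is therefore a product of two intertwining operators.

3. If $V$ and $\bar V$ are strongly rational, their module categories $\mathcal C_V$ and $\mathcal C_{\bar V}$ are modular [H2]. Then $F$ is a commutative algebra with trivial twist in $\mathcal C_V\boxtimes\mathcal C_{\bar V}^{\rm rev}$, and this algebra determines $F$ up to isomorphism [HK], [Ko].

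## 2 Degenerate Virasoro modules and the free boson

Let $L(1,h)$ be the irreducible Virasoro module of central charge 1 and lowest weight $h\ge0$. It is *degenerate* if $h=n^2/4$ with $n\in\mathbb N=\{0,1,\dots\}$. Its character is given by
$$\eta(\tau)\operatorname{ch}L(1,h)=\begin{cases}q^{n^2/4}-q^{(n+2)^2/4},&h=n^2/4,\\ q^h,&\text{otherwise.}\end{cases}\tag{2.1}$$

Let $U$ be the vertex operator algebra of the root lattice $A_1$. Its automorphism group is $PGL_2(\mathbb C)\supset SO(3)$.

The modules $L(1,j^2)$, $j\in\mathbb N$, generate a vertex tensor category equivalent to the symmetric category $\operatorname{Rep}PGL_2(\mathbb C)$ [Mc1], [CJORY]. The module $L(1,j^2)$ corresponds to the representation of dimension $2j+1$. Extensions of $L(1,0)$ by such modules correspond to commutative algebras [HKL], [CMY], and $U$ corresponds to the algebra of regular functions. The next proposition is a known consequence (compare [C], [X], [X2]).

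**Proposition 2.1.** *For a $c=1$ theory, the sum $V_{\deg}$ of the degenerate Virasoro submodules of $V$ is a subalgebra. It is isomorphic to $U^G$ for a closed subgroup $G\subset SO(3)$. The multiplicity of $L(1,j^2)$ in $V$ is the dimension of the space of $G$-invariants in the representation of dimension $2j+1$.*

*Proof.* The degenerate modules are $C_1$-cofinite and the others are not. The image of an intertwining operator on two $C_1$-cofinite modules is $C_1$-cofinite [Mi]. Hence $V_{\deg}$ is a subalgebra, and it is simple because it is unitary. The corresponding commutative algebra has no nonzero proper invariant ideal, and its invariants are the scalars. By [Ma] it is the coordinate ring of an affine homogeneous space. The stabilizer is then reductive, so it is conjugate to the complexification of a closed subgroup of $SO(3)$. ∎

These dimensions determine $G$ up to conjugacy. For $O(2)$ and the noncyclic finite groups they are
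$$1-j+\lfloor j/N_1\rfloor+\lfloor j/N_2\rfloor+\lfloor j/N_3\rfloor. \tag{2.2}$$
Here $(N_1,N_2,N_3)$ is $(2,2,\infty)$ for $O(2)$ and $(2,2,N)$ for the dihedral group $D_N$ of order $2N$. It is $(2,3,3)$, $(2,3,4)$, $(2,3,5)$ for $A_4$, $S_4$, $A_5$.

Let $\mathcal H$ be the Heisenberg vertex operator algebra with generator $\alpha$, normalized by $\alpha(1)\alpha=2\cdot\mathbf 1$. Let $\mathcal H_p$ be the Fock module with $\alpha(0)=p$, of lowest weight $p^2/4$. The involution $\theta:\alpha\mapsto-\alpha$ maps $\mathcal H_p$ to $\mathcal H_{-p}$. It also acts on the twisted Fock module $\mathcal H_\theta$, of lowest weight $1/16$. Superscripts $\pm$ denote its eigenspaces.

The algebra $\mathcal H^+=U^{O(2)}$ is generated by $\omega$ and its primary vector of weight 4 [DG]. We write $\mathcal Y$ for the standard $\theta$-equivariant vertex operators, normalized as in [FLM]:
$$\mathcal H_p\otimes\mathcal H_{p'}\to\mathcal H_{p+p'}\{z\},\qquad \mathcal H_p\otimes\mathcal H_\theta\to\mathcal H_\theta\{z\}.$$

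**Theorem 2.2** ([DN], [Ab]). *The irreducible $\mathcal H^+$-modules are the untwisted modules $\mathcal H^\pm$ and $\mathcal H_p\cong\mathcal H_{-p}$ $(p\neq0)$, and the twisted modules $\mathcal H_\theta^\pm$. All fusion rules are at most 1, and a nonzero intertwining operator involves zero or two twisted modules. If its first argument is untwisted, it is a multiple of an operator obtained from $\mathcal Y$ by restriction, projection to $\theta$-eigenspaces and the identifications $\theta$.*

For $\lambda=(p,\bar p)\in\mathbb R^2$ put
$$x=\tfrac12(p+\bar p),\qquad y=\tfrac12(p-\bar p),\qquad Q(\lambda)=\tfrac14(p^2-\bar p^2)=xy,\qquad(\lambda,\lambda')=xy'+x'y .$$
Put $\mathcal H_\lambda=\mathcal H_p\otimes\mathcal H_{\bar p}$ and $\mathcal H_{\rm tw}=\mathcal H_\theta\otimes\mathcal H_\theta$. On these spaces $\mathcal Y$ denotes the product of the operator in $z$ and the operator in $\bar z$.

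We use two free field identities. Let $v_1\in\mathcal H_{\lambda_1}$ and $v_2\in\mathcal H_{\lambda_2}$, and let $v_3$ lie in $\mathcal H_{\lambda_3}$ or $\mathcal H_{\rm tw}$. For real $z_1>z_2>z_1-z_2>0$,
$$\mathcal Y(v_1,z_1)\mathcal Y(v_2,z_2)v_3=\mathcal Y(\mathcal Y(v_1,z_1-z_2)v_2,z_2)v_3 .\tag{2.3}$$
If $(\lambda_1,\lambda_2)\in\mathbb Z$, then
$$\mathcal Y(v_1,z)v_2=(-1)^{(\lambda_1,\lambda_2)}e^{zL(-1)+\bar z\bar L(-1)}\mathcal Y(v_2,-z)v_1.\tag{2.4}$$

## 3 The results of this paper

The even unimodular lattices in $(\mathbb R^2,Q)$ are
$$\Lambda_R=\{\lambda:(x,y)=(m/R,nR),\ m,n\in\mathbb Z\},\qquad R>0.$$
For a discrete subgroup $\Lambda$ put $\Theta_\Lambda=\sum_{\lambda\in\Lambda}q^{p^2/4}\bar q^{\bar p^2/4}$. The circle theory of radius $R$ has partition function $Z_R=Z_{1/R}=\Theta_{\Lambda_R}/|\eta|^2$. Put
$$Z(R_1,R_2,R_3)=\tfrac12\,(Z_{R_1}+Z_{R_2}+Z_{R_3}-Z_1).$$
The reflection orbifold has partition function $Z(2,2,R)$, which for $R=1$ equals $Z_2$. The three isolated theories have partition functions $Z(2,3,3)$, $Z(2,3,4)$ and $Z(2,3,5)$ [G].

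Our first two results use only the spectrum.

**Definition 3.1.** An *admissible spectrum* is a function $M:[0,\infty)^2\to\mathbb N$ with $M(0,0)=1$, supported where $h-\bar h\in\mathbb Z$, such that
$$Z(\tau)=\sum M(h,\bar h)\operatorname{ch}L(1,h)\,\overline{\operatorname{ch}L(1,\bar h)}$$
converges absolutely on the upper half plane and is invariant under $\tau\mapsto-1/\tau$.

The Virasoro multiplicities of a $c=1$ theory form an admissible spectrum.

**Theorem 3.2.** *For every admissible spectrum, $Z$ is a finite linear combination of the functions $Z_R$.*

**Theorem 3.3.** *For every admissible spectrum, $Z=Z(R_1,R_2,R_3)$, where the triple is one of*
$$(1,R,R')\ \ (R,R'\ge1),\qquad(2,2,R)\ \ (R>1),\qquad(2,3,3),\qquad(2,3,4),\qquad(2,3,5).$$

The spectrum alone cannot give more than this.

**Example 3.4.** The function $Z(1,R,R')=\frac12(Z_R+Z_{R'})$ comes from an admissible spectrum for all $R$ and $R'$. Indeed, nonzero lattice vectors occur in pairs $\pm\lambda$, and every Fock character is a sum of irreducible Virasoro characters. For $R\ne R'$ this function is not on Ginsparg's list.

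The next three results use the operator product expansion.

**Theorem 3.5.** *If a $c=1$ theory has partition function $Z(1,R,R')$ with $R,R'\ge1$, then $R=R'$, and the theory is determined by $R$ up to isomorphism.*

**Theorem 3.6.** *For $R>1$ and $R\ne2$, any two $c=1$ theories with partition function $Z(2,2,R)$ are isomorphic.*

**Theorem 3.7.** *Any two $c=1$ theories with the same partition function $Z(2,2,2)$, $Z(2,3,3)$, $Z(2,3,4)$ or $Z(2,3,5)$ are isomorphic.*

Together these give the main result.

**Theorem 3.8.** *The partition function of a $c=1$ theory is one of*
$$Z_R\ \ (R\ge1),\qquad Z(2,2,R)\ \ (R>1),\qquad Z(2,3,3),\qquad Z(2,3,4),\qquad Z(2,3,5).$$
*Two $c=1$ theories with the same partition function are isomorphic as full vertex operator algebras.*

## 4 Proof of Theorem 3.2

We identify a function $f$ on $\mathbb R^2$ of locally finite support with the measure $\sum f(\lambda)\delta_\lambda$, and write $\delta_C$ for the indicator function of a set $C$. A *lattice* is a discrete subgroup of rank 2. A *trigonometric polynomial* is a finite linear combination of unitary characters.

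We use two elementary facts repeatedly. Cosets of incommensurable lattices meet in a set of density zero. A trigonometric polynomial that vanishes on a subset of density one of a lattice coset vanishes on the whole coset.

On tempered distributions define
$$(Sf)(\lambda')=\int f(\lambda)e^{-2\pi i(\lambda,\lambda')}\,dx\,dy,\qquad Tf=e^{2\pi iQ}f .$$
We call $f$ *invariant* if $Sf=Tf=f$. For $\tau,\sigma$ in the upper half plane put
$$\Phi_f(\tau,\sigma)=\frac{\langle f,\ e^{\pi i(\tau p^2+\sigma\bar p^2)/2}\rangle}{\eta(\tau)\eta(\sigma)} .$$
Then
$$\Phi_{Sf}(\tau,\sigma)=\Phi_f(-1/\tau,-1/\sigma),\qquad\Phi_{Tf}(\tau,\sigma)=\Phi_f(\tau+1,\sigma-1).\tag{4.1}$$

Write $|\eta|^2Z=\sum a(h,\bar h)q^h\bar q^{\bar h}$. Define $\mu$ by dividing $a(h,\bar h)$ equally among the points $(\pm2\sqrt h,\pm2\sqrt{\bar h})$. Then $\mu$ takes values in $\frac14\mathbb Z$ and $\mu(0)=1$. Its support is locally finite and lies in $\{Q\in\mathbb Z\}$. By (2.1),
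$$\mu(\lambda)\ge0\quad\text{if }p\notin\mathbb Z\text{ and }\bar p\notin\mathbb Z .$$

**Lemma 4.1.** *The measure $|\mu|$ has polynomial growth, and $\mu$ is invariant.*

*Proof.* Take $\tau=it$ with $t\to0$. By (2.1) and modular invariance,
$$(1-q)^2\sum M(h,\bar h)q^{h+\bar h}\le(|\eta|^2Z)(it)=t^{-1}(|\eta|^2Z)(i/t)=O(t^{-1}).$$
So $M$, and hence $|\mu|$, has polynomial growth. Clearly $T\mu=\mu$.

Since $\Phi_\mu(\tau,-\bar\tau)=Z(\tau)$, the holomorphic functions $\Phi_{S\mu}$ and $\Phi_\mu$ agree for $\sigma=-\bar\tau$, hence everywhere. Differentiating at $\tau=\sigma=i$ shows that $S\mu-\mu$ annihilates all Hermite functions that are even in $p$ and in $\bar p$. It is itself even in both variables, so it is zero. ∎

Let $u$ and $\bar u$ be multiplication by $e^{2\pi ip}$ and $e^{2\pi i\bar p}$. Let $v$ and $\bar v$ be translation by $(p,\bar p)=(2,0)$ and $(0,2)$. These four operators commute, so the Laurent polynomial ring $\mathcal A$ in them acts on tempered distributions. Conjugation acts by
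$$S:(u,v,\bar u,\bar v)\mapsto(v,u^{-1},\bar v^{-1},\bar u),\qquad T:(u,v,\bar u,\bar v)\mapsto(u,uv,\bar u,\bar u^{-1}\bar v).\tag{4.2}$$
With $D(w)=2-w-w^{-1}$, put
$$s_1=D(u)D(\bar u),\qquad s_2=Ss_1S^{-1}=D(v)D(\bar v),\qquad s_3=Ts_2T^{-1}=D(uv)D(\bar u^{-1}\bar v).$$
Thus $s_1$ is multiplication by $s=16\sin^2(\pi p)\sin^2(\pi\bar p)$.

**Lemma 4.2.** *We have $s_1\mu=\sum_iP_i\delta_{L_i}$, a finite sum in which the $L_i$ are pairwise incommensurable lattices and the $P_i$ are trigonometric polynomials.*

*Proof.* The measure $s_1\mu$ is positive, and its Fourier transform is $s_2\mu$. Choose a Schwartz function $g\ge0$ with $g\ge1$ on the unit disc and $Sg$ compactly supported. The pairing of $s_1\mu$ with any translate of $g$ is at most the finite sum $\sum|s_2\mu|\,|Sg|$. So $s_1\mu$ has uniformly bounded mass on unit discs.

The measures $r^{-2}g(\cdot/r)s_1\mu$, $r\ge1$, therefore have bounded total mass. Since $s_2\mu$ has locally finite support, their Fourier transforms converge pointwise to $(Sg)(0)s_2\mu$ as $r\to\infty$. Take a weak limit point on the Bohr compactification. It shows that $c=4s_2\mu$, as a function on the *discrete* group $\mathbb R^2$, is a Fourier–Stieltjes transform.

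Cohen's theorem [Co] says that an integer valued Fourier–Stieltjes transform on a discrete abelian group is a finite linear combination of indicator functions of cosets. Collect commensurable subgroups and pass to their intersections. This gives $c=\sum c_i$, where each $c_i\ne0$ is a finite combination of cosets of a subgroup $\Sigma_i$, and the $\Sigma_i$ are pairwise incommensurable.

We claim that every $\Sigma_i$ is discrete. Write $\Sigma\preceq\Sigma'$ if $\Sigma\cap\Sigma'$ has finite index in $\Sigma$. If $\Sigma$ is not discrete and $\Sigma\preceq\Sigma'$, then $\Sigma'$ is not discrete. So if the claim fails, some $\preceq$-maximal group, say $\Sigma_1$, is not discrete.

The groups $\Sigma_1\cap\Sigma_i$, $i\ne1$, have infinite index in $\Sigma_1$. The support of $c$ contains a coset $a+\Sigma_1$, except for finitely many cosets of these subgroups, say $n$ of them. By B. H. Neumann's lemma, a group is not a finite union of cosets of subgroups of infinite index. Hence there are $t_0,\dots,t_n\in\Sigma_1$ that are pairwise incongruent modulo each $\Sigma_1\cap\Sigma_i$. For every $z\in a+\Sigma_1$, one of the points $z+t_k$ avoids the exceptional cosets. Thus finitely many translates of the locally finite support of $c$ cover $\Sigma_1$. This contradiction proves the claim.

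Now apply $S^{-1}$. By Poisson summation, a coset of a lattice gives a multiple of a character times $\delta_L$, where $L$ is the dual lattice. Cosets of discrete groups of rank 0 or 1 give measures without atoms. Since $s_1\mu$ is atomic, it equals the sum of the terms of the first kind. Finally, the indicator function of a sublattice is a trigonometric polynomial on the larger lattice, so commensurable lattices can be combined. ∎

A *rational plane* is the $\mathbb Q$-span $E$ of a lattice on which $Q$ takes rational values. Let $\mathcal P_E$ be the span of the $\delta_{a+L}$, where $a\in E$ and $L\subset E$ is a lattice. The sum $\mathcal P=\bigoplus_E\mathcal P_E$ is direct.

An element of $\mathcal P_E$ is a function on $L^*/L$ for some even lattice $L$. On such functions $S$ and $T$ act by the Weil representation, which has finite image. So $S$ and $T$ preserve each $\mathcal P_E$, and every element of $\mathcal P$ has a finite orbit under the group they generate.

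**Lemma 4.3.** *There is $\nu_1\in\mathcal P$ with $s_1(\mu-\nu_1)=0$.*

*Proof.* Fix one term $P\delta_L$ in Lemma 4.2. Outside a subset of $L$ of density zero we have $P=s\mu$. The characters occurring in $P$ and $s$ map $L$ to a torus. Let $X$ be the closure of the image, so that $P$ and $s$ are real analytic functions on $X$. Let $L'$ be the preimage of the identity component of $X$. Each coset $C$ of $L'$ in $L$ is equidistributed in a component $X_C$.

If $s$ vanishes on $X_C$, then so does $P$, and we put $c_C=0$. Otherwise $P/s$ is continuous where $s\ne0$, and it takes values in $\frac14\mathbb Z$ on a dense subset. It is therefore locally constant. By analyticity, $P=c_Cs$ on $X_C$ for a constant $c_C$. Hence $P\delta_L=s\sum_Cc_C\delta_C$.

Suppose $c_C\ne0$. The zero set of $s$ in $X_C$ is closed and has measure zero, so $\mu=c_C$ on a subset of $C$ of density one. In coordinates on $L'$, this subset contains a $3\times3$ block of points. The quadratic polynomial $Q$ is integral on the block, hence on all of $C$. Taking second differences shows that the bilinear form is integral on $L'$. Thus $L$ spans a rational plane and $\delta_C\in\mathcal P$. Summing over the terms of Lemma 4.2 gives $\nu_1$. ∎

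We next recover the part of $\mu$ that $s_1$ annihilates.

**Lemma 4.4.** *We have $\mu=\nu_0+\mu_0$, where both terms are invariant, $\nu_0\in\mathcal P$, and $\mu_0$ is supported where $p^2,\bar p^2\in\mathbb Z$.*

*Proof.* We first show that for $j=1,2,3$, every $d\in\mathcal P$ is a sum $d^0+d'$ of elements of $\mathcal P$ with
$$s_jd^0=0,\qquad\text{and}\qquad s_jad'=0\ \Rightarrow\ ad'=0\quad\text{for all }a\in\mathcal A.\tag{4.3}$$
Since $S$ and $T$ preserve $\mathcal P$ and normalize $\mathcal A$, it suffices to take $j=1$.

After passing to sublattices, we may assume that each coset occurring in $d$ either lies in $\{s=0\}$ or meets it in a set of density zero. Let $d^0$ and $d'$ collect the cosets of the first and second kinds. The translations $v$ and $\bar v$ preserve $\{s=0\}$. So $ad'$ can be written as $\sum P_C\delta_C$, with trigonometric polynomials $P_C$ and cosets $C$ of the second kind that meet one another in sets of density zero. If $s_1ad'=0$, each $P_C$ vanishes on a subset of $C$ of density one, hence on $C$. This proves (4.3).

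Put $\nu_2=S\nu_1$ and $\nu_3=T\nu_2$, so that $s_j(\mu-\nu_j)=0$ for each $j$. Suppose $\nu\in\mathcal P$ satisfies $s_i(\mu-\nu)=0$ for all $i<j$. Apply (4.3) to $d=\nu_j-\nu$. For $i<j$,
$$s_js_id'=s_is_jd=s_is_j(\mu-\nu)-s_is_j(\mu-\nu_j)=0,$$
and so $s_id'=0$. Also $s_j(\mu-\nu-d')=s_j(\mu-\nu_j)+s_jd^0=0$. Thus $\nu+d'$ satisfies the equations for all $i\le j$. By induction there is $\nu\in\mathcal P$ such that $s_1,s_2,s_3$ all annihilate $\mu-\nu$.

Consider the ideals $\mathfrak m=(u-1,v-1)$ and $\bar{\mathfrak m}=(\bar u-1,\bar v-1)$ of $\mathcal A$. At a common zero of $s_1,s_2,s_3$, either two of $u,v,uv$ equal 1, or two of $\bar u,\bar v,\bar u^{-1}\bar v$ equal 1. By the Nullstellensatz, $(\mathfrak m\bar{\mathfrak m})^k$ annihilates $\mu-\nu$ for some $k$. This ideal is stable under (4.2). So it also annihilates $\mu_0=\mu-\nu_0$, where $\nu_0$ is the average of the finite orbit of $\nu$.

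In particular $(u-1)^k(\bar u-1)^k\mu_0=0$, so $p\in\mathbb Z$ or $\bar p\in\mathbb Z$ on the support of $\mu_0$. Since $T\mu_0=\mu_0$, we also have $p^2-\bar p^2\in4\mathbb Z$ there. Hence both squares are integers. ∎

**Lemma 4.5.** *An invariant element of $\mathcal P$ is a finite linear combination of the $\delta_{\Lambda_R}$.*

*Proof.* It suffices to consider a nonzero invariant $f\in\mathcal P_E$.

Suppose $Q$ is anisotropic on $E$. Then $E$ is a real quadratic field and $Q$ is a rational multiple of the norm. Let $\ell$ be a ramified prime. Since $E\otimes\mathbb Q_\ell$ is a field,
$$M_\ell=\{z\in E\otimes\mathbb Q_\ell:Q(z)\in\mathbb Z_\ell\}$$
is an even $\mathbb Z_\ell$-lattice. It is not self-dual, since otherwise its discriminant would make $\ell$ unramified.

Let $L$ be the lattice generated by the support of $f$. From $Tf=f$ we get $L_\ell\subset M_\ell$. The function $f=Sf$ is periodic under $L^*$, so $L^*\subset L$. Thus $M_\ell^*\subset L_\ell^*\subset L_\ell\subset M_\ell$, a contradiction.

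So $Q$ is isotropic on $E$. After a rescaling $(x,y)\mapsto(Rx,y/R)$, which commutes with $S$ and $T$, we may assume that $E=\{x,y\in\mathbb Q\}$. Let $\tilde f(x,\xi)$ be the Fourier transform of $f$ in $y$ alone. Then $T$ and $S$ send $\tilde f$ to $\tilde f(x,\xi-x)$ and $\tilde f(-\xi,x)$. Hence $\tilde f$ is an $SL_2(\mathbb Z)$-invariant function on $N^{-1}\mathbb Z^2/N\mathbb Z^2$ for some $N$. Its value depends only on the order of the argument, so it is a combination of functions $\delta_{t\mathbb Z^2}$. The inverse transform of $\delta_{t\mathbb Z^2}$ is a multiple of $\delta_{\Lambda_{1/t}}$. ∎

**Lemma 4.6.** *The function $\Phi_{\mu_0}(\tau,-\bar\tau)$ is a multiple of $Z_1$.*

*Proof.* Write $\Phi=\Phi_{\mu_0}$. By the support condition, $\eta(\tau)\eta(\sigma)\Phi$ is a power series in $e^{\pi i\tau/2}$ and $e^{\pi i\sigma/2}$. In particular $\Phi(\tau+4,\sigma)=e^{-\pi i/3}\Phi(\tau,\sigma)$.

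By (4.1), $\Phi(\gamma\tau,\gamma^*\sigma)=\Phi(\tau,\sigma)$ for $\gamma\in SL_2(\mathbb Z)$, where $\gamma^*$ is the conjugate of $\gamma$ by $\operatorname{diag}(1,-1)$. So every conjugate of $\tau\mapsto\tau+4$, acting on $\tau$ alone, multiplies $\Phi$ by $e^{-\pi i/3}$. The same is true of
$$\chi_i(\tau)=\eta(\tau)^{-1}\sum_{p\in i+2\mathbb Z}q^{p^2/4},\qquad i=0,1,$$
whose span is stable under $SL_2(\mathbb Z)$.

These conjugates generate the image of $\Gamma(4)$ in $PSL_2(\mathbb Z)$. The modular curve of $\Gamma(4)$ has genus zero, with the classical coordinate $\chi_1/\chi_0$. For fixed $\sigma$, the quotient $\Phi/\chi_0$ is a function on this curve, holomorphic away from the cusps.

At the cusp $\gamma\infty$, the function $\eta(\tau)\Phi(\gamma\tau,\sigma)$ is a power series in the local coordinate $q^{1/4}$, and $\chi_0(\gamma\tau)=a\chi_0(\tau)+b\chi_1(\tau)$. So $\Phi/\chi_0$ is regular there if $a\ne0$. If $a=0$, it has at most a simple pole, and this cusp is the pole of $\chi_1/\chi_0$. Hence $\Phi(\cdot,\sigma)$ lies in the span of $\chi_0$ and $\chi_1$.

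The same holds in the variable $\sigma$, so $\Phi=\sum b_{ij}\chi_i(\tau)\chi_j(\sigma)$. Invariance under $T$ gives $b_{01}=b_{10}=0$, and invariance under $S$ gives $b_{00}=b_{11}$. Finally $Z_1=|\chi_0|^2+|\chi_1|^2$. ∎

Theorem 3.2 follows from Lemmas 4.4, 4.5 and 4.6.

## 5 Proof of Theorem 3.3

The counting in this section is of the kind used by Kiritsis [Ki] in the rational case. By Theorem 3.2, $Z=\sum_{R\ge1}c_RZ_R$, or equivalently
$$\mu=\sum_{R\ge1}\tfrac12c_R(\delta_{\Lambda_R}+\delta_{\Lambda_{1/R}}).$$

Fix $R>1$ and let $\ell$ be a large prime. The point $\lambda$ with $(x,y)=(1/R,\ell R)$ lies in $\Lambda_{R'}$ only for $R'=R$ and $R'=\ell R$. So $\mu(\lambda)=c_R/2$.

We can choose $\ell$ so that neither of the numbers $1/R\pm\ell R$ is an integer. Otherwise one choice of sign would give an integer for two primes. Then $R=a/b$ would be rational, say in lowest terms, and $ab\mid b^2\pm\ell a^2$ would force $a=1$, contrary to $R>1$.

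For such $\ell$, the number $2c_R=4\mu(\lambda)$ is the multiplicity of a module with two nondegenerate factors. So $2c_R\in\mathbb N$. Since $\sum c_R=\mu(0)=1$, the coefficients are uniquely determined and
$$Z=\tfrac12\bigl(Z_{R_1}+\dots+Z_{R_k}-(k-2)Z_1\bigr),\qquad R_i>1 .$$

Put $N_i=ab$ if $R_i=a/b$ in lowest terms, and $N_i=\infty$ if $R_i$ is irrational. Then $N_i\ge2$, and $R_i=N_i$ when $N_i$ is a prime power. For $n\ne0$, the point $(p,\bar p)=(2n,0)$ lies in $\Lambda_{R_i}$ exactly when $N_i$ divides $n$. By (2.1), the multiplicity $m_j=M(j^2,0)=M(0,j^2)$ is
$$m_j=\sum_{|n|\le j}\mu(2n,0)=1-(k-2)j+\sum_{i=1}^k\lfloor j/N_i\rfloor .\tag{5.1}$$

From $m_1=3-k\ge0$ we get $k\le3$. If $k\le2$, then $Z$ has the form $Z(1,R,R')$.

Let $k=3$ and $N_1\le N_2\le N_3$. The inequality $m_2\ge0$ gives $N_1=2$, and then $m_3\ge0$ gives $N_2\le3$. If $N_2=2$, we have the triple $(2,2,R)$. If $N_2=3$, then $m_5=\lfloor5/N_3\rfloor-1\ge0$ gives $N_3\in\{3,4,5\}$. This proves the theorem.

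## 6 Proof of Theorem 3.5

We begin with a reduction that will also be used in Section 7. Let $\Gamma$ be either the trivial group or the group $\{\pm1\}^2$ generated by $\theta$ on the left and on the right. Suppose that a $c=1$ theory $F$ contains $(\mathcal H\otimes\mathcal H)^\Gamma$ as a $\kappa$-stable subalgebra with the same Virasoro elements.

Let $F^0$ be the sum of the summands of $F$ that are untwisted on both sides. Let $F^1$ be the sum of those that are twisted on both sides. If $\Gamma$ is trivial, then $F=F^0$. By unitarity and Theorem 2.2 we can write
$$F^0=\Bigl(\bigoplus_{\lambda\in\mathbb R^2}N_\lambda\otimes\mathcal H_\lambda\Bigr)^\Gamma,\qquad F^1=(B\otimes\mathcal H_{\rm tw})^\Gamma .$$
Here $N=\bigoplus N_\lambda$ and $B$ are $\Gamma$-modules with $\gamma N_\lambda=N_{\gamma\lambda}$. The spaces $N_\lambda$ and $B$ are finite-dimensional, and $N_0^\Gamma=\mathbb C$. The set of $\lambda$ with $N_\lambda\ne0$ is locally finite and lies in $\{Q\in\mathbb Z\}$.

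By Section 1 and the fusion rules, there are unique $\Gamma$-equivariant products
$$N_\lambda\times N_{\lambda'}\to N_{\lambda+\lambda'},\qquad N\times B\to B$$
such that, for $z>0$, the action of $F^0$ on $F^0\oplus F^1$ is the tensor product of these products with $\mathcal Y(\cdot,z)$. The first product vanishes unless $(\lambda,\lambda')\in\mathbb Z$.

**Lemma 6.1.** *The space $N$ is a unital associative algebra and $B$ is a unital $N$-module. For $n\in N_\lambda$ and $n'\in N_{\lambda'}$ with $(\lambda,\lambda')\in\mathbb Z$, we have $nn'=(-1)^{(\lambda,\lambda')}n'n$. The pairing $N_\lambda\times N_{-\lambda}\to\mathbb C$ obtained by multiplying and averaging over $\Gamma$ is nondegenerate.*

*Proof.* The vacuum gives the unit. The commutation rule follows from skew-symmetry and (2.4). The kernel of the pairing is graded and $\Gamma$-stable. It corresponds to a submodule of $F^0$ in the radical of the invariant form, so it is zero.

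It remains to show that $t(n_1,n_2,n_3)=n_1(n_2n_3)-(n_1n_2)n_3$ vanishes for homogeneous $n_1,n_2\in N$ and for $n_3$ in some $N_\lambda$ or in $B$. Fix $z_1,z_2$ as in (2.3), and let $\Psi(v_1,v_2,v_3)$ be the common value of its two sides, in the graded completion. For $\gamma=(\gamma_1,\gamma_2,\gamma_3)\in\Gamma^3$ put
$$\Psi_\gamma(v_1,v_2,v_3)=\Psi(\gamma_1v_1,\gamma_2v_2,\gamma_3v_3).$$
Associativity in $F$, applied to the invariant vectors $\sum_{\gamma_i}\gamma_in_i\otimes\gamma_iv_i$, gives
$$\sum_{\gamma\in\Gamma^3}t(\gamma_1n_1,\gamma_2n_2,\gamma_3n_3)\otimes\Psi_\gamma=0 .$$
So it suffices to show that the nonzero maps $\Psi_\gamma$ are linearly independent.

Let $f(w)$ be a rational function with poles only at $z_1,z_2,0,\infty$, multiplied by $w^{1/2}$ in the twisted case. The Jacobi identity for the left current gives
$$\alpha_\infty(f)\,\Psi_\gamma=\sum_{i=1}^3\epsilon_i(\gamma)\,\Psi_\gamma\circ\alpha_i(f).$$
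Here $\epsilon_i(\gamma)=\pm1$ is the left component of $\gamma_i$. The operators $\alpha_1(f),\alpha_2(f),\alpha_3(f),\alpha_\infty(f)$ are the combinations of modes given by expanding $f$ at $z_1,z_2,0,\infty$.

Given $v_1,v_2,v_3$ and $i$, we can choose $f$ so that $\alpha_i(f)$ acts on $v_i$ as any prescribed mode, while the other two operators annihilate their vectors. Vectors of the form $\alpha(r)v$ span each Fock module. Hence a relation $\sum c_\gamma\Psi_\gamma=0$ implies $\sum\epsilon_i(\gamma)c_\gamma\Psi_\gamma=0$. The same holds for the right components. These signs separate the elements of $\Gamma^3$, so every $c_\gamma$ is zero. ∎

If $N_0=\mathbb C$, the lemma shows that every nonzero homogeneous element is invertible. Then $N$ is a twisted group algebra of a discrete even subgroup $\Lambda\subset\mathbb R^2$. Such a subgroup has covolume at least 1 with respect to $dx\,dy$, and
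$$\lim_{t\to0}\,t\,\Theta_\Lambda(it)=1/\operatorname{covol}\Lambda,\tag{6.1}$$
where the covolume is infinite if the rank is less than 2. If $\Lambda=\Lambda_R$, then $N$ is generated by two invertible elements $n_1,n_2$, of degrees $(x,y)=(1/R,0)$ and $(0,R)$, with the single relation $n_1n_2=-n_2n_1$.

We now prove the theorem; compare [Mo]. By (5.1), $F_{1,0}$ and $F_{0,1}$ are nonzero. A nonzero $\kappa$-fixed vector in $F_{1,0}$ generates a $\kappa$-stable Heisenberg subalgebra. The difference between $\omega$ and its Virasoro element is $\kappa$-fixed and has central charge 0, so it has norm 0 and vanishes. The same is true on the right.

Thus the reduction applies with $\Gamma$ trivial, and $N_0=\mathbb C$. We obtain $Z_F=\Theta_\Lambda/|\eta|^2$. Modular invariance and (6.1) give $\operatorname{covol}\Lambda=1$, so $\Lambda=\Lambda_{R''}$ for some $R''$. After changing the sign of the right current if necessary, $R''\ge1$. The uniqueness of the coefficients in Section 5 gives $R=R'=R''$. The graded algebra $N$, and hence $F$, is determined by $R$.

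## 7 Proof of Theorem 3.6

Here $m_1=0$ and $m_2=1$. By Proposition 2.1, (2.2) and (5.1), $V_{\deg}\cong U^G$, where $G$ is $O(2)$ or a dihedral group. So $V$ contains $\mathcal H^+$. This subalgebra is $\kappa$-stable, because it is generated by $\omega$ and the unique line of primary vectors of weight 4. The same holds for $\bar V$. We apply Section 6 with $\Gamma=\{\pm1\}^2$, and now write $\theta=(-1,-1)$.

Since $m_1=0$, neither $\mathcal H^-\otimes\mathcal H^+$ nor $\mathcal H^+\otimes\mathcal H^-$ occurs in $F$. So $N_0=\mathbb C\oplus N_0^-$, where $N_0^-$ is the multiplicity space of $\mathcal H^-\otimes\mathcal H^-$.

We first show that $N_0^-\ne0$. Suppose instead that $N_0=\mathbb C$. Of the nine points $(2a,2b)$ with $a,b\in\{0,\pm1\}$, all lie in $\Lambda_1$, five lie in $\Lambda_2$, and at least one lies in $\Lambda_R$. Hence
$$\dim F_{1,1}=\sum_{a,b}\mu(2a,2b)\ge\tfrac12(1+10-9)=1 .$$
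The weights of twisted modules lie in $\frac1{16}+\frac12\mathbb Z$. So $N_\lambda\ne0$ for one of $\lambda=(2,0),(2,2),(0,2)$.

In the first two cases take $0\ne n\in N_\lambda$ and $\gamma=(1,-1)$. The element $n\cdot\gamma n\in N_{(4,0)}$ is nonzero. It is fixed by $\gamma$, because $(\lambda,\gamma\lambda)$ is even. Thus $F$ contains $\mathcal H_4\otimes\mathcal H^+$, which supplies a second primary vector of weight $(4,0)$. This contradicts $m_2=1$. The third case is symmetric.

By Lemma 6.1, $N_0^-$ now contains an element $e$ with $e^2=1$, and $N_0^-=eN_0^\Gamma=\mathbb Ce$.

We next show that $F=F^0\oplus F^1$. Let $b$ lie in a summand that is twisted on exactly one side, and let $a,a'\in\mathcal H^-\otimes\mathcal H^-\subset F$. By Theorem 2.2, the coefficients of $Y(a,z)b$ have $h-\bar h\in\frac12+\mathbb Z$, so they vanish. By associativity, the vertex operator of every coefficient of $Y(a',z)a$ annihilates $b$. Since $e^2=1$, the vacuum is such a coefficient for suitable $a$ and $a'$. Hence $b=0$.

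The central idempotents $e_\pm=\frac12(1\pm e)$ are interchanged by $\Gamma$ and fixed by $\theta$. Put $N'=e_+N$ and $B'=e_+B$. Only $\mathcal H_\theta^+\otimes\mathcal H_\theta^+$ and $\mathcal H_\theta^-\otimes\mathcal H_\theta^-$ can occur in $F^1$, since $h-\bar h$ is an integer. So $\theta$ acts trivially on $B$. Multiplication by $e_+$ gives identifications, compatible with the vertex operators,
$$F^0\cong\Bigl(\bigoplus_\lambda N'_\lambda\otimes\mathcal H_\lambda\Bigr)^\theta,\qquad F^1\cong B'\otimes\mathcal H_{\rm tw}^\theta .$$
Since $N'_0=\mathbb Ce_+$, the algebra $N'$ is a twisted group algebra of a discrete even subgroup $\Lambda$.

We determine $\Lambda$ and $d=\dim B'$ from the partition function. Put
$$\Theta_-=\Bigl|\sum_{n\in\mathbb Z}(-1)^nq^{n^2}\Bigr|^2,\qquad\Theta_{\rm tw}=\sum_{\substack{p,\bar p\in\frac12+\mathbb N\\ p^2-\bar p^2\in4\mathbb Z}}q^{p^2/4}\bar q^{\bar p^2/4}.$$
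The free field characters give $2|\eta|^2Z_F=\Theta_\Lambda+\Theta_-+2d\,\Theta_{\rm tw}$. Separating the points of $\Lambda_2$ according to whether $x$ is an integer gives $2\Theta_{\Lambda_2}-\Theta_{\Lambda_1}=\Theta_-+4\Theta_{\rm tw}$. Therefore
$$\Theta_\Lambda=\Theta_{\Lambda_R}+(4-2d)\Theta_{\rm tw}.$$

The term with $(|p|,|\bar p|)=(\frac52,\frac32)$ occurs in $\Theta_{\rm tw}$. It does not occur in $\Theta_{\Lambda_R}$, since $R\ne2$. Hence $d\le2$. On the other hand $t\,\Theta_{\rm tw}(it)\to\frac14$, so (6.1) gives
$$2-d/2=1/\operatorname{covol}\Lambda\le1 .$$
Thus $d=2$, the lattice $\Lambda$ is unimodular, and $\Theta_\Lambda=\Theta_{\Lambda_R}$. After interchanging $e_+$ and $e_-$ if necessary, $\Lambda=\Lambda_R$.

Rescale the generators $n_1,n_2$ of $N'$ so that $\theta n_i=n_i^{-1}$. By equivariance, $n_i$ and $\theta n_i$ act identically on $B'$. So $B'$ is a module for the algebra with relations $n_1^2=n_2^2=1$ and $n_1n_2=-n_2n_1$. This is the algebra of $2\times2$ matrices, and $B'$ is its unique simple module. Consequently $R$ determines the algebra $F^0$ and its module $F^1$ up to isomorphism, and the endomorphisms of this module are scalars.

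Skew-symmetry determines $Y$ on $F^1\otimes F^0$. By Theorem 2.2, $Y$ maps $F^1\otimes F^1$ into $F^0$, and this map is determined by the invariant forms on $F^0$ and $F^1$. The form on $F^0$ is determined by its vertex operators. The form on $F^1$ is unique up to a nonzero scalar, which can be absorbed by rescaling $F^1$. Hence $F$ is determined by $R$.

## 8 Proof of Theorem 3.7

Here the $R_i$ are integers, so every point of the support of $\mu$ with $\bar p=0$ has $p\in2\mathbb Z$. Thus $V=V_{\deg}$. By Proposition 2.1, (2.2) and (5.1), we have $V\cong\bar V\cong U^G$, where $G$ is $D_2$, $A_4$, $S_4$ or $A_5$, respectively. This algebra is strongly rational, by [CM] for the solvable groups and by [X1] for $A_5$. Let $\mathcal C$ be its module category.

We recall the structure of $\mathcal C$ from [Mc2]. The summands of $U$ generate a subcategory $\operatorname{Rep}G$, whose regular algebra is $U$. The category $\mathcal C_U$ of $U$-modules in $\mathcal C$ is a $G$-graded fusion category. Its component of degree $g$ consists of the $g$-twisted $U$-modules.

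If $g$ is a rotation through $2\pi a$, there are two irreducible $g$-twisted modules, $U_a$ and $U_{a+1}$. In terms of the current along the axis of $g$,
$$U_a=\bigoplus_{p\in a+2\mathbb Z}\mathcal H_p .$$
Each component has Frobenius–Perron dimension 2, so these modules are invertible. They form a central extension $\tilde G$ of $G$ by $\{U_0,U_1\}$.

The dual of $U_{1/2}$ is $U_{-1/2}\not\cong U_{1/2}$. Hence $U_1$ is the only involution in $\tilde G$. The Sylow subgroups of $\tilde G$ are therefore cyclic or generalized quaternion, and
$$H^2(\tilde G,\mathbb C^\times)=0.\tag{8.1}$$

For a simple object $W$ of $\mathcal C_U$, let $a(W)\in[0,1]$ be the least $|p|$ occurring in it. Its weights modulo $\mathbb Z$ form the set $a^2/4+a\mathbb Z$, where $a=a(W)$. Only fractions $a$ with denominator at most 5 occur. One checks directly that they give distinct sets, and that only the set for $a=0$ contains 0.

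Every simple object of $\mathcal C$ occurs in some $W$. So the simple objects with trivial twist are exactly those of $\operatorname{Rep}G$. Also, every simple object other than $V$ has positive lowest weight. It follows that all dimensions in $\mathcal C$ are positive, and that
$$e^{-\pi/12t}\operatorname{ch}X(it)\longrightarrow\dim X/\sqrt{\dim\mathcal C}\qquad(t\to0).$$

Now $F$ is a connected commutative algebra in $\mathcal C\boxtimes\mathcal C^{\rm rev}$. It has a nondegenerate invariant form and positive dimension, so it is separable [KO]. By the definition of $V$ and $\bar V$, its intersection with either factor is the unit object. Modular invariance gives $e^{-\pi/6t}Z_F(it)\to1$, so $\dim F=\dim\mathcal C$.

By [DNO, Theorem 3.6], an algebra with these properties is the algebra $\bigoplus_XX\boxtimes\phi(X)^*$ determined by a braided autoequivalence $\phi$ of $\mathcal C$. Changing the identification $\bar V\cong U^G$ by an element of the normalizer of $G$ in $SO(3)$ composes $\phi$ with the induced autoequivalence. It suffices to show that $\phi$ is trivial after such a change.

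Since $h-\bar h$ is integral on $F$, the functor $\phi$ preserves twists. It therefore preserves $\operatorname{Rep}G$ and, up to isomorphism, its regular algebra $U$. So it induces a tensor autoequivalence $\phi_U$ of $\mathcal C_U$ and an automorphism $\psi$ of $\tilde G$. Preservation of twists gives $a(\psi W)=a(W)$.

The automorphism of $G$ induced by $\psi$ thus preserves rotation angles, so it is conjugation by an element of $SO(3)$. After the change above we may assume that it is the identity. Then $\psi$ is multiplication by a homomorphism $\chi:G\to\{U_0,U_1\}$.

- For $A_4$ and $A_5$, the homomorphism $\chi$ is trivial.
- For $S_4$, the sign character would change $a=\frac14$ into $a=\frac34$, so again $\chi$ is trivial.
- For $D_2$, the group $\tilde G$ is the quaternion group, and every such $\psi$ is inner.

In all cases $\psi$ is inner. A tensor autoequivalence of $\mathcal C_U$ that fixes the simple objects is given by a class in $H^2(\tilde G,\mathbb C^\times)$. So by (8.1), $\phi_U$ is isomorphic to conjugation by an invertible object. It therefore induces the trivial autoequivalence of the Drinfeld center of $\mathcal C_U$.

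Since $\mathcal C$ is modular, the free module functor embeds $\mathcal C$ as a full braided subcategory of this center [DMNO]. On that subcategory the induced autoequivalence is $\phi$. Hence $\phi$ is isomorphic to the identity. This proves Theorem 3.7 and completes the proof of Theorem 3.8.

## References

[Ab] T. Abe, Fusion rules for the free bosonic orbifold vertex operator algebra, *J. Algebra* 229 (2000).

[AMT] M. S. Adamo, Y. Moriwaki and Y. Tanimoto, Osterwalder–Schrader axioms for unitary full vertex operator algebras, arXiv:2407.18222.

[BPZ] A. Belavin, A. Polyakov and A. Zamolodchikov, Infinite conformal symmetry in two-dimensional quantum field theory, *Nucl. Phys. B* 241 (1984).

[C] S. Carpi, On the representation theory of Virasoro nets, *Comm. Math. Phys.* 244 (2004).

[CIZ] A. Cappelli, C. Itzykson and J.-B. Zuber, The A-D-E classification of minimal and $A_1^{(1)}$ conformal invariant theories, *Comm. Math. Phys.* 113 (1987).

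[CJORY] T. Creutzig, C. Jiang, F. Orosz Hunziker, D. Ridout and J. Yang, Tensor categories arising from the Virasoro algebra, *Adv. Math.* 380 (2021).

[CM] S. Carnahan and M. Miyamoto, Regularity of fixed-point vertex operator subalgebras, arXiv:1603.05645.

[CMY] T. Creutzig, R. McRae and J. Yang, Direct limit completions of vertex tensor categories, *Commun. Contemp. Math.* 24 (2022).

[Co] P. J. Cohen, On a conjecture of Littlewood and idempotent measures, *Amer. J. Math.* 82 (1960).

[DG] C. Dong and R. Griess, Rank one lattice type vertex operator algebras and their automorphism groups, *J. Algebra* 208 (1998).

[DMNO] A. Davydov, M. Müger, D. Nikshych and V. Ostrik, The Witt group of non-degenerate braided fusion categories, *J. Reine Angew. Math.* 677 (2013).

[DN] C. Dong and K. Nagatomo, Classification of irreducible modules for the vertex operator algebra $M(1)^+$, *J. Algebra* 216 (1999).

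[DNO] A. Davydov, D. Nikshych and V. Ostrik, On the structure of the Witt group of braided fusion categories, *Selecta Math.* 19 (2013).

[DVV] R. Dijkgraaf, E. Verlinde and H. Verlinde, $c=1$ conformal field theories on Riemann surfaces, *Comm. Math. Phys.* 115 (1988).

[FLM] I. Frenkel, J. Lepowsky and A. Meurman, *Vertex Operator Algebras and the Monster*, Academic Press, 1988.

[G] P. Ginsparg, Curiosities at $c=1$, *Nucl. Phys. B* 295 (1988).

[H1] Y.-Z. Huang, Virasoro vertex operator algebras, the (nonmeromorphic) operator product expansion and the tensor product theory, *J. Algebra* 182 (1996).

[H2] Y.-Z. Huang, Rigidity and modularity of vertex tensor categories, *Commun. Contemp. Math.* 10 (2008).

[HK] Y.-Z. Huang and L. Kong, Full field algebras, *Comm. Math. Phys.* 272 (2007).

[HKL] Y.-Z. Huang, A. Kirillov and J. Lepowsky, Braided tensor categories and extensions of vertex operator algebras, *Comm. Math. Phys.* 337 (2015).

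[Ki] E. Kiritsis, Proof of the completeness of the classification of rational conformal field theories with $c=1$, *Phys. Lett. B* 217 (1989).

[KO] A. Kirillov and V. Ostrik, On a $q$-analogue of the McKay correspondence and the ADE classification of $\widehat{\mathfrak{sl}}_2$ conformal field theories, *Adv. Math.* 171 (2002).

[Ko] L. Kong, Full field algebras, operads and tensor categories, *Adv. Math.* 213 (2007).

[Ma] A. Magid, Equivariant completions of rings with reductive group action, *J. Pure Appl. Algebra* 49 (1987).

[Mc1] R. McRae, On the tensor structure of modules for compact orbifold vertex operator algebras, *Math. Z.* 296 (2020).

[Mc2] R. McRae, Twisted modules and $G$-equivariantization in logarithmic conformal field theory, *Comm. Math. Phys.* 383 (2021).

[Me] Y. Meyer, *Nombres de Pisot, nombres de Salem et analyse harmonique*, Lecture Notes in Math. 117, Springer, 1970.

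[Mi] M. Miyamoto, $C_1$-cofiniteness and fusion products for vertex operator algebras, in *Conformal Field Theories and Tensor Categories*, Springer, 2014.

[Mo] Y. Moriwaki, Two-dimensional conformal field theory, full vertex algebra and current-current deformation, *Adv. Math.* 427 (2023).

[R] A. Riesen, Associated varieties of finite-group orbifolds, arXiv:2611.03611.

[X] F. Xu, Strong additivity and conformal nets, *Pacific J. Math.* 221 (2005).

[X1] S. Xu, $C_2$-cofiniteness and rationality of the icosahedral orbifold $V_{L_2}^{A_5}$, arXiv:2608.13872.

[X2] S. Xu, Classification of strongly rational vertex operator algebras with central and effective central charge one, arXiv:2609.29489.
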